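\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist{nosep,leftmargin=2.2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Surface Term and Fluctuations of RVE]{Surface Term and Gaussian Fluctuations of Representative Volume Element in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

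\begin{document}
\begin{abstract}
We determine the leading error of the representative volume element for scalar divergence-form equations with measurable, possibly nonsymmetric random coefficients, in every dimension $d\ge2$ and at arbitrary contrast. Under Dirichlet, Neumann, periodic or mixed conditions on a cell of side $L$, the bias is a sum of face contributions of order $1/L$ plus an algebraically smaller remainder, and the fluctuation is asymptotically Gaussian at the scale $L^{-d/2}$. The surface term is generically nonzero, even under periodic conditions.
\end{abstract}
\maketitle

\section{Introduction}

The effective conductivity of a heterogeneous material is usually obtained from a finite specimen. One cuts a cube out of the material, imposes artificial boundary conditions, and compares the mean flux with the mean gradient. This is the representative volume element (RVE) method \cite{Durlofsky,Kanit,YueE}. For the operator $-\nabla\cdot a(x/\epsilon)\nabla$ and a cube of side $\delta$, it produces a matrix $\A_L$ that depends on $L=\delta/\epsilon$. The basic question is how $\A_L$ differs from the effective matrix $\A$, and how the difference depends on the boundary condition.

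For periodic media, an error bound of order $1/L$ was proved by \textsc{E, Ming and Zhang} \cite{EMZ} for Dirichlet conditions, and by \textsc{Du and Ming} \cite{DuMing} also for Neumann and periodic conditions. The mixed condition prescribes a pressure drop between two opposite faces and no flow through the others. It is harder, because the homogenized solution may be singular where the two conditions meet. \textsc{Ming and Yu} \cite{MingYu} recently obtained the first-order bound for it in the plane, using a stream function. \textsc{Carney, Dussinger and Engquist} \cite{CDE} proposed that the leading error is $1/L$ times a periodic function of $L$. They proved this on intervals and thin strips and tested it numerically on squares. Periodic boundary layers along rational faces were analysed by \textsc{Allaire and Amar} \cite{AllaireAmar}.

For random media, convergence is due to \textsc{Bourgeat and Piatnitski} \cite{BP}, and rates for the Dirichlet and Neumann energies are given in \cite{AKM}. The error is well understood when the \emph{law} of the medium is periodized. The bias is then essentially of order $L^{-d}$ \cite{GNO,CJOX}, and the fluctuation is Gaussian \cite{Rossignol,GloriaNolen,DGO}. This device needs a statistical model, and does not apply to a measured specimen. For specimens, \textsc{Egloffe, Gloria, Mourrat and Nguyen} \cite{EGMN} conjectured that the bias is a surface effect of order $1/L$, under periodic as well as Dirichlet conditions. \textsc{Clozeau, Josien, Otto and Xu} \cite{CJOX} argued formally that this order is generic, even for isotropic media, and \textsc{Schneider, Josien and Otto} \cite{SJO} traced it numerically to the particles cut by the boundary. \textsc{Biskup, Salvi and Wolff} \cite{BSW} proved a central limit theorem for affine Dirichlet data at small contrast, leaving other boundary conditions and general contrast open. \textsc{Bella, Fischer, Josien and Raithel} \cite{BFJR} estimated the Dirichlet boundary layer for $d\ge3$ and justified an oversampling formula that avoids it.

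We show that, for all these boundary conditions,
\begin{equation}\label{eq:intro}
\A_L=\A+\frac SL+\frac{\mathcal N_L}{L^{d/2}}+\mathcal O(L^{-1-\gamma}),
\end{equation}
provided that the reconstruction is well defined on a homogeneous specimen. Here $S$ is a deterministic sum over the faces of the cell, $\mathcal N_L$ converges in law to a centred Gaussian matrix, and $\gamma>0$. The result holds for $d\ge2$, at any contrast, and without symmetry or smoothness. We also prove that $S$ is generically nonzero. This establishes the predictions of \cite{EGMN,CJOX} and removes the two restrictions in \cite{BSW}, for continuum media that are local functions of independent variables (\cite{EGMN,BSW} concern lattices). Periodic media are a special case, for which \eqref{eq:intro} gives the leading term proposed in \cite{CDE}. For symmetric media in dimensions two and three the remainder is smaller than $L^{-d/2}$, so extrapolation from two standard cells attains the central limit rate. Elliptic systems are not treated.

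As in \cite{MingYu}, we test with adjoint correctors. The stream function is replaced by a deterministic estimate: up to a small loss, the boundary layer decays like the inverse distance to the boundary, uniformly up to edges and corners. We identify $S$ by coupling cells of different sizes. For the fluctuations we use the martingale decomposition of \cite{BSW}, and the same decay estimate replaces their smallness assumption.

Section~\ref{sec:main} contains the statements. Section~\ref{sec:tech} develops the boundary estimates and constructs the surface coefficients. The expansion and its sharpness are proved in Section~\ref{sec:proofs}.

\section{Cell problems and the main result}\label{sec:main}

Let $d\ge2$ and $Y=(0,1)^d$, and write $\av f_D$ for the average of $f$ over a set or face $D$. Let $\mathbb M(\lambda,\Lambda)$ be the set of $d\times d$ matrices $B$ with $\xi\cdot B\xi\ge\lambda|\xi|^2$ and $\xi\cdot B\xi\ge\Lambda^{-1}|B\xi|^2$ for all $\xi$. A \emph{medium} is a random field
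\begin{equation}\label{eq:medium}
a(z+x)=\mathfrak a\bigl(x,(\omega_{z+k})_{|k|_\infty\le1}\bigr),\qquad z\in\Z^d,\ x\in Y,
\end{equation}
where the $\omega_z$ are independent and identically distributed in a standard Borel space, and $\mathfrak a$ is measurable with values in $\mathbb M(\lambda,\Lambda)$. Any finite range reduces to the range one by a dilation. Examples are periodic coefficients, random checkerboards, Poisson inclusions of bounded size, and local functions of white noise. The medium is \emph{$\R^d$-stationary} if its law is invariant under all translations.

For $p\in\R^d$, the corrector $\chi_p$ has a $\Z^d$-stationary, square integrable gradient with $\E\av{\nabla\chi_p}_Y=0$, and
\[
\nabla\cdot a(p+\nabla\chi_p)=0\quad\text{in }\R^d,\qquad \A p:=\E\av{a(p+\nabla\chi_p)}_Y .
\]

The cell is $Q=\vartheta+(0,L)^d$, with $\vartheta\in\R^d$ and real $L\ge1$. A physical cell $x_*+\delta Y$ corresponds to $\vartheta=x_*/\epsilon$ and $L=\delta/\epsilon$. Label each face Dirichlet, Neumann or periodic, the periodic labels coming in opposite pairs. Such a pair is called a \emph{seam} and is counted as one face. Let $V$ consist of the functions in $H^1(Q)$ that vanish on the Dirichlet faces and have equal traces on the two sides of every seam. Given vectors $p,g$ of length at most one, the \emph{cell problem} is
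\begin{equation}\label{eq:cell}
u-p\cdot x\in V,\qquad \int_Q(a\nabla u-g)\cdot\nabla\varphi=0\quad\text{for all }\varphi\in V .
\end{equation}
It determines $\nabla u$. Let $\bar u$ solve the same problem with $\A$ in place of $a$. Then $\nabla\bar u(\vartheta+Lx)=\nabla U(x)$ for a function $U$ on $Y$ that is independent of $L$ and $\vartheta$. Our main result describes the residual
\[
R:=\av{a\nabla u}_Q-\A\av{\nabla u}_Q .
\]
Unless stated otherwise, constants depend only on $d,\lambda,\Lambda$ and the exponents displayed.

\begin{theorem}\label{thm:main}
For every medium and every cell problem, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $\gamma=\gamma(d,\lambda,\Lambda)>0$ and deterministic matrices $\cS_\Gamma$, one for each face, such that $|\cS_\Gamma|\le C$ and
\begin{equation}\label{eq:bias}
\Bigl|\E R-\frac1L\sum_\Gamma\cS_\Gamma\av{\nabla\bar u}_\Gamma\Bigr|\le CL^{-1-\gamma}.
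\end{equation}
One may take some $\gamma>1/2$ if $\A$ is symmetric, and any $\gamma<1$ if $\bar u$ is affine. The matrix $\cS_\Gamma$ depends only on the law of $a$, the label and normal of $\Gamma$, and the position modulo one of the hyperplane or hyperplanes carrying $\Gamma$. For $\R^d$-stationary media the position is irrelevant.
\item We have $\E|R-\E R|^2\le CL^{-d}$. There is a matrix-valued Gaussian white noise $W$, whose covariance depends only on the law of $a$, such that
\[
L^{d/2}(R-\E R)\longrightarrow\int_YW(\mathrm dx)\nabla U(x)\qquad\text{in law as }L\to\infty .
\]
The convergence is joint for finitely many cell problems on the same specimen.
\end{enumerate}
\end{theorem}

A \emph{scheme} consists of $d$ cell problems, with solutions $u_1,\dots,u_d$. The Dirichlet and periodic schemes use one label on all faces and $(p,g)=(e_j,0)$. The Neumann scheme uses Neumann faces and $(p,g)=(0,e_j)$. The mixed scheme uses $(e_j,0)$, with Dirichlet faces normal to $e_j$ and Neumann faces elsewhere. Let $F$, $G$ and $\bar G$ have the columns $\av{a\nabla u_j}_Q$, $\av{\nabla u_j}_Q$ and $\av{\nabla U_j}_Y$, and set $\A_L:=FG^{-1}$.

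We assume that $\bar G$ is invertible, which means that the scheme is well defined on a homogeneous specimen with conductivity $\A$. For the first three schemes this is automatic, and the $U_j$ are affine. The same is true of the mixed scheme if $\A$ is diagonal. For $d=2$, the mixed scheme has invertible $\bar G$ for every $\A$, by \cite[Theorem~2.1]{MingYu}. Define $S$ by
\[
S\bar Ge_j=\sum_\Gamma\cS_\Gamma\av{\nabla\bar u_j}_\Gamma,
\]
where the faces carry the labels of the $j$-th problem. The matrix $S$ is $1$-periodic in $L$ and $\vartheta$, and is constant for $\R^d$-stationary media.

\begin{corollary}\label{cor:main}
Let $\gamma$ be an exponent given by Theorem~\ref{thm:main} for all problems of the scheme. As $L\to\infty$, the matrix $G$ is invertible with probability tending to one, and \eqref{eq:intro} holds with a deterministic remainder and
\[
\mathcal N_L\longrightarrow\int_YW(\mathrm dx)\,[\nabla U_1|\cdots|\nabla U_d]\,\bar G^{-1}\qquad\text{in law}.
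\]
For periodic media $\mathcal N_L=0$. If $\gamma>d/2-1$, and either the medium is $\R^d$-stationary or $L$ runs through the integers, then $L^{d/2}(2\A_{2L}-\A_L-\A)$ converges in law to a centred Gaussian matrix.
\end{corollary}

The condition $\gamma>d/2-1$ always holds for $d=2$. For $d=3$ it can be met if $\A$ is symmetric or the $U_j$ are affine. When the $U_j$ are affine, the limit of $\mathcal N_L$ is $W(Y)$, whatever the boundary condition. For the Dirichlet and periodic schemes $G=I$, so \eqref{eq:bias} reads $\E\A_L=\A+S/L+\mathcal O(L^{-1-\gamma})$ for every $\gamma<1$.

Neither of the two leading terms can be omitted.

\begin{proposition}\label{prop:sharp}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $a$ be symmetric and $\R^d$-stationary. For the Dirichlet scheme, $\xi\cdot S\xi>0$ unless $\nabla\chi_\xi=0$. For the Neumann scheme, $\xi\cdot S\xi<0$ unless $a(\xi+\nabla\chi_\xi)=\A\xi$.
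\item There is an isotropic $\R^d$-stationary scalar field $b$ with $|b|\le1$ such that, for the media $(1+\tau b)I$, the periodic and mixed schemes have $\tr S\ne0$ for all $\tau$ outside a discrete subset of $(-1,1)$.
\item Let $a$ be any $\R^d$-stationary medium, and let $a'$ be an independent nonexceptional medium from \textup{(ii)}. The periodic scheme for $(1-\tau)a+\tau a'$ has $S\ne0$ for all but finitely many $\tau\in[0,1]$.
\item If $a=\omega_zI$ on $z+Y$ and $\omega_0$ is not constant, then $\xi\cdot W(Y)\xi$ has positive variance for every $\xi\ne0$.
\end{enumerate}
\end{proposition}

\section{Main Technical Results}\label{sec:tech}

We assume $L\ge64$, since the estimates are trivial for bounded $L$ once the $\cS_\Gamma$ have been constructed. We fix $|\xi|\le1$ and sum over repeated coordinate indices. Starred objects belong to $a^\top$, whose effective matrix is $\A^\top$. Every statement also holds with $a$ and $a^\top$ exchanged.

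\subsection{Correctors and local norms}

The only input from quantitative homogenization is a weak form of the optimal corrector bounds. See \cite[Chapter~7]{AK} for general $\Z^d$-stationary fields, \cite[Chapters~4 and~6]{AKM} for symmetric fields, and \cite[Corollary~2]{GO} for $\R^d$-stationary fields.

\begin{lemma}\label{lem:corr}
There are skew-symmetric matrix fields $\sigma_p\in H^1_{\rm loc}(\R^d)$, linear in $p$, with
\[
a(p+\nabla\chi_p)-\A p=\nabla\cdot\sigma_p,\qquad(\nabla\cdot\sigma)_i:=\partial_j\sigma_{ij}.
\]
Let $\Phi$ collect $\chi_k,\sigma_k,\chi_k^*,\sigma_k^*$ for the directions $p=e_k$. For all $\kappa>0$, $1\le q<\infty$ and $z\in\Z^d$,
\[
\E\|\Phi-\av\Phi_Y\|_{L^2(z+Y)}^q\le C(1+|z|)^\kappa .
\]
\end{lemma}

Normalize $\Phi$ to have zero mean on one lattice cube meeting $Q$, and put
\[
M:=1+\max\{\|\Phi\|_{L^2(z+Y)}:\ z\in\Z^d,\ \operatorname{dist}(z,Q)\le10d\}.
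\]
Bounding the maximum by a sum of high powers gives $\E M^q\le CL^\kappa$ for all $q$ and $\kappa$. By Caccioppoli's inequality, $\nabla\chi_k$, $\nabla\cdot\sigma_k$ and their starred versions have $L^2$ norm at most $CM$ on unit cubes meeting $Q$. We write $X\preceq X'$ if, for every $\kappa>0$,
\[
X\le CM^CL^\kappa X'\qquad\text{with }C=C(d,\lambda,\Lambda,\kappa).
\]
If $X'$ is deterministic, this implies $\E X\le CL^\kappa X'$ for every $\kappa>0$.

Let $\widehat Q$ be $\overline Q$ with the two sides of each seam glued together, with the distance induced by the maximum norm. We regard $\partial Q$, including the seams, as a subset of $\widehat Q$. Balls $B_r(x)$ are taken in $\widehat Q$, and
\[
[f]_{r,x}:=\av{|f|^2}_{B_r(x)}^{1/2}.
\]
For each $i$, consider the distance from $x$ to the nearer face normal to $e_i$. Let $t(x)\le\rho(x)\le\rho_*(x)$ be the three smallest of these numbers, with $\rho_*:=L/2$ if $d=2$. Thus $t$ is the distance to $\partial Q$, $\rho$ is the distance to the edges, and $B_{\rho(x)}(x)$ meets at most one face. Fix a smooth cutoff $\zeta$ with bounded derivatives, equal to one on $\{t\le1/2\}$ and to zero on $\{t\ge1\}$.

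Suppose that $\nabla\cdot a^\top\nabla h=0$ in an open subset of $Q$, and let $f$ be a Lipschitz vector field with compact support in that subset. Then
\begin{equation}\label{eq:flux}
\int f\cdot(a-\A)^\top\nabla h=\int\nabla f_k\cdot(\chi_ka^\top+\sigma_k)\nabla h .
\end{equation}
For this standard identity (compare \cite{DGO,GO}), write $(a-\A)e_k=\nabla\cdot\sigma_k-a\nabla\chi_k$, test the equation with $f_k\chi_k$, and use that $\nabla\cdot(f_k\sigma_k)$ is divergence free.

Now let $f$ be supported in a ball $B\subset\widehat Q$, and let the equation hold in $B\setminus\partial Q$. Applying \eqref{eq:flux} to $(1-\zeta)f$ and estimating $\zeta f$ directly, we get
\begin{equation}\label{eq:fluxbound}
\Bigl|\int_Qf\cdot(a-\A)^\top\nabla h\Bigr|
\le C\int_B\Bigl(\mathbf 1_{\{t<1\}}\sup_{\partial Q}|f|+\sup|\nabla f|\Bigr)(1+|\Phi|)|\nabla h| .
\end{equation}

\subsection{Regularity near faces and edges}

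We call $w\in H^1(B)$ a \emph{local solution} in a ball $B\subset\widehat Q$ if it vanishes on the Dirichlet faces and $\int a\nabla w\cdot\nabla\varphi=0$ for all $\varphi\in V$ supported in $B$. We use the same term for $a^\top$.

\begin{lemma}\label{lem:DG}
There is $\alpha=\alpha(d,\lambda,\Lambda)\in(0,1/2)$ such that the following hold for any coefficient with values in $\mathbb M(\lambda,\Lambda)$ and $0<s\le r\le L$. A local solution in $B_r(x)$ satisfies
\begin{equation}\label{eq:morrey}
[\nabla w]_{s,x}\le C(r/s)^{1-\alpha}[\nabla w]_{r,x},\qquad
[\nabla w]_{r/2,x}\le C\av{|\nabla w|}_{B_r(x)}.
\end{equation}
The solution of a cell problem satisfies $[\nabla u]_{s,x}\le C(L/s)^{1-\alpha}$.
\end{lemma}

\begin{proof}
Extend $w$, or $u-p\cdot x$, oddly across Dirichlet faces, evenly across Neumann faces, and periodically across seams. Under a reflection $J$ the coefficient becomes $JaJ$, which has the same ellipticity. The claims thus become interior estimates. In the last case the equation has the divergence of a bounded field on its right-hand side, and $\av{|\nabla u|^2}_Q\le C$. They follow from the De Giorgi--Nash H\"older estimate and local boundedness \cite[Chapter~8]{GT}, together with the Caccioppoli and Poincar\'e inequalities.
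\end{proof}

On a flat face, homogenization improves this estimate. We use the compactness method of \textsc{Avellaneda and Lin} \cite{AL}.

\begin{lemma}\label{lem:flat}
Let $y\in\partial Q$ and $1\le s\le r\le L$. A local solution in $B_r(y)$ satisfies
\[
[\nabla w]_{s,y}\preceq\bigl(1+r/\rho(y)\bigr)^{1-\alpha}[\nabla w]_{r,y}.
\]
\end{lemma}

\begin{proof}
The scales larger than $\rho(y)$ are handled by \eqref{eq:morrey}, so assume $r\le\rho(y)$. Given $\kappa>0$, we claim that there are $\tau\in(0,1/4)$ and $K\ge1$, depending only on $d,\lambda,\Lambda,\kappa$, such that
\[
[\nabla w]_{\tau r,y}\le\tau^{-\kappa}[\nabla w]_{r,y}\qquad\text{if }KM\le r\le\rho(y).
\]
Iteration then proves the lemma, since passing from the scale $KM$ to any smaller $s\ge1$ costs at most $C(KM)^{d/2}$.

Suppose that the claim fails for a given $\tau$ and $K=n\to\infty$, say for the transposed coefficient. Rescale to $r=1$. Along a subsequence we obtain coefficients $a_n$ and local solutions $w_n$ with $[\nabla w_n]_{1,0}=1$ on a fixed half cube with a fixed label, or on a full cube in the case of a seam. Except in the Dirichlet case, subtract the mean of $w_n$. We may assume that $w_n\to w$ weakly in $H^1$ and strongly in $L^2$, and that $\A_n\to\A_\infty$.

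The rescaled correctors have $L^2$ norm at most $C/n$. By \eqref{eq:flux}, $(a_n-\A_n)^\top\nabla w_n\to0$ in distributions away from the face. This sequence is bounded in $L^2$, so it converges weakly to zero on the whole ball. Hence $w$ is a local solution for the constant matrix $\A_\infty^\top$, and $|\nabla w|\le C$ in $B_{1/2}$. In the Dirichlet case $w(0)=0$. In all cases Caccioppoli's inequality gives
\[
\limsup_n\,[\nabla w_n]_{\tau,0}\le C\tau^{-1}[w-w(0)]_{2\tau,0}\le C_0(d,\lambda,\Lambda).
\]
This is a contradiction if $\tau^{-\kappa}>C_0$.
\end{proof}

We next bound the singularities of the homogenized solution. For $\alpha\le\beta\le1$, define
\[
N:=(L/\rho_*)^{1-\alpha}(\rho_*/\rho)^{1-\beta}.
\]

\begin{lemma}\label{lem:ubar}
For $k=0,1,2$ we have $|\nabla^{k+1}\bar u|\le C\rho^{-k}N$. This holds with $\beta=\alpha$ in general, with some $\beta(\lambda,\Lambda)>1/2$ if $\A$ is symmetric, and with $\beta=1$ if $\bar u$ is affine.
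\end{lemma}

\begin{proof}
The ball $B_{\rho(x)}(x)$ meets at most one face, where the boundary condition becomes homogeneous after subtracting an affine function of bounded slope. Constant-coefficient regularity gives
\[
|\nabla^{k+1}\bar u(x)|\le C\rho(x)^{-k}\bigl(1+[\nabla\bar u]_{\rho(x),x}\bigr).
\]
Lemma~\ref{lem:DG} now gives the case $\beta=\alpha$. The affine case is immediate, since $N\ge1$.

Let $\A$ be symmetric. We may assume $\rho(x)\le\rho_*(x)/4$. Let $y$ be the projection of $x$ on the nearest edge. In $B_{\rho_*(x)}(y)$, a linear change of variables turns the operator into the Laplacian in a wedge of opening at most $\omega(\lambda,\Lambda)<\pi$. If seams are present, the wedge is replaced by a half space or the whole space. By separation of variables, every nonconstant homogeneous harmonic function of locally finite energy with the homogeneous boundary conditions has degree at least $\mu:=\min\{1,\pi/(2\omega)\}>1/2$.

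Let $e(r)$ be the Dirichlet integral of $\bar u-p\cdot x$ over the Euclidean ball of radius $r$ about $y$ in the new variables. Comparison with the harmonic replacement gives $e(s)\le C(s/r)^{d-2+2\mu}e(r)+Cr^d$ for $s\le r\le c\rho_*(x)$. For fixed $\beta\in(1/2,\mu)$, Campanato's iteration yields
\[
[\nabla\bar u]_{2\rho(x),y}\le C\bigl(\rho_*(x)/\rho(x)\bigr)^{1-\beta}\bigl(1+[\nabla\bar u]_{\rho_*(x),y}\bigr).
\]
By Lemma~\ref{lem:DG}, the right-hand side is at most $CN(x)$.
\end{proof}

The weight $N$ varies by a bounded factor on $B_{\rho(x)/2}(x)$, and $[N]_{1,x}\le C\av N_{B_1(x)}$. For each of the three choices of $\beta$, integration in the variables $t<\rho<\rho_*$ gives
\begin{gather}
\int_{\{\rho<r\}}N\le CL^{d-1-\beta}r^{1+\beta},\qquad
\int_{\partial Q\cap\{\rho<r\}}N\le CL^{d-1-\beta}r^{\beta},\label{eq:N1}\\
\int_QN^2\le CL^d,\qquad\int_Q\frac{N^2}{1+t}\le CL^{d-\beta}\log L.\label{eq:N2}
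\end{gather}
In particular, the face averages in \eqref{eq:bias} are well defined and bounded.

\subsection{Uniform decay of the boundary layer}

Define the \emph{adjoint cell corrector} $v$ by
\begin{equation}\label{eq:v}
v-\xi\cdot x\in V,\qquad\int_Q(a^\top\nabla v-\A^\top\xi)\cdot\nabla\varphi=0\quad\text{for all }\varphi\in V,
\end{equation}
and its boundary layer by $\theta:=v-\xi\cdot x-\chi_\xi^*$. The Neumann data in \eqref{eq:v} are chosen so that the homogenized solution is $\xi\cdot x$, which has no edge singularity.

\begin{lemma}\label{lem:decay}
Let $x\in\widehat Q$ and $s=s(x):=\max\{1,t(x)/4\}$. Then
\begin{equation}\label{eq:decay}
[\nabla\theta]_{s,x}\preceq1/s .
\end{equation}
Consequently, for $1\le r\le L$,
\begin{equation}\label{eq:decay2}
[\nabla\theta]_{1,x}\preceq(1+t(x))^{-\alpha},\qquad[\nabla v]_{1,x}\preceq1,\qquad
\int_{B_r(x)}(1+|\Phi|)|\nabla\theta|\preceq r^{d-1}.
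\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. A source supported near the boundary.}
The function $\tilde\theta:=\theta+\zeta\chi^*_\xi$ belongs to $V$. The field $\nabla\cdot((1-\zeta)\sigma_\xi^*)$ is orthogonal to all gradients. Hence
\[
\int_Qa^\top\nabla\tilde\theta\cdot\nabla\varphi=\int_Qh_0\cdot\nabla\varphi\quad(\varphi\in V),\qquad
h_0:=a^\top\nabla(\zeta\chi_\xi^*)-\nabla\cdot(\zeta\sigma^*_\xi).
\]
The field $h_0$ is supported in $\{t\le1\}$, and $[h_0]_{2,y}\le CM$ for every $y$.

Let $f$ be supported in $B_s(x)$ with $\|f\|_{L^2}=1$, and let $w\in V$ satisfy $\int(a\nabla w-f)\cdot\nabla\varphi=0$ for all $\varphi\in V$. Then
\begin{equation}\label{eq:dual}
\Bigl|\int f\cdot\nabla\tilde\theta\Bigr|=\Bigl|\int h_0\cdot\nabla w\Bigr|\le CM\int_{\partial Q}[\nabla w]_{2,y}\,\mathrm dy .
\end{equation}

\medskip\noindent\textbf{Step 2. Decay of $w$.}
Let $s\le r\le L$, and let $f'$ be supported outside $B_r(x)$ with $\|f'\|_{L^2}=1$. The solution $w'\in V$ of the adjoint problem with source $f'$ is a local solution in $B_r(x)$, and $\|\nabla w'\|_{L^2}\le C$. Since $\int f'\cdot\nabla w=\int f\cdot\nabla w'$, the first estimate in \eqref{eq:morrey} gives
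\[
\|\nabla w\|_{L^2(\widehat Q\setminus B_r(x))}\le C(s/r)^{d/2-1+\alpha}.
\]
Suppose that $y\in\partial Q$ has distance between $r$ and $2r$ from $x$, where $r\ge4s$. Then $w$ is a local solution in $B_{r/2}(y)$, a ball disjoint from $B_{r/2}(x)$. By Lemma~\ref{lem:flat},
\[
[\nabla w]_{2,y}\preceq\bigl(1+r/\rho(y)\bigr)^{1-\alpha}r^{-d/2}(s/r)^{d/2-1+\alpha}.
\]
The edges have codimension one in $\partial Q$, so the first factor has integral at most $Cr^{d-1}$ over these $y$. Their contribution to \eqref{eq:dual} is therefore $\preceq s^{d/2-1}(s/r)^\alpha$, which is summable over dyadic $r\ge4s$. Boundary points at distance less than $4s$ exist only if $s=1$, and they contribute at most $CM$. Thus $\|\nabla\tilde\theta\|_{L^2(B_s(x))}\preceq s^{d/2-1}$. The support of $\zeta$ also meets $B_s(x)$ only if $s=1$, and \eqref{eq:decay} follows.

\medskip\noindent\textbf{Step 3. Consequences.}
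Since $\theta$ is $a^\top$-harmonic in $Q$, \eqref{eq:morrey} and \eqref{eq:decay} give the first two bounds in \eqref{eq:decay2}, and the third when $r\le t(x)/4$. For larger $r$, cover $B_r(x)$ by balls $B_{s(x')}(x')$ of radius at most $Cr$, using at most $C(r/s)^{d-1}$ balls with radius in each dyadic interval $[s,2s]$. By \eqref{eq:decay} and the Cauchy--Schwarz inequality, each contributes $\preceq s^{d-1}$. There are at most $C\log L$ dyadic intervals.
\end{proof}

\subsection{Boundary functionals and surface coefficients}

For a vector field $f$ on $\widehat Q$, set
\[
\cL_Q(f):=\int_Qf\cdot(a-\A)^\top\nabla v,\qquad
\|f\|_s:=\sup_{\partial Q}|f|+\sup|\nabla f|+s\sup|\nabla^2f| .
\]
We first show that the expectation of $\cL_Q$ is of surface order.

\begin{lemma}\label{lem:size}
If $f\in C^2$ is supported in a ball of radius $s\in[1,L]$, then
\[
|\E\cL_Q(f)|\le CL^\kappa s^{d-1}\|f\|_s .
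\]
\end{lemma}

\begin{proof}
Write $\nabla v=(\xi+\nabla\chi^*_\xi)+\nabla\theta$. The contribution of $\nabla\theta$ is bounded by \eqref{eq:fluxbound} and \eqref{eq:decay2}. The field $\E[(a-\A)^\top(\xi+\nabla\chi_\xi^*)]$ is periodic with zero mean, so it equals $\Delta\Psi$ for a periodic $\Psi$ with $\|\Psi\|_{H^2(Y)}\le C$. Its contribution is
\[
\int_Q\zeta f\cdot\Delta\Psi+\int_Q\Delta((1-\zeta)f)\cdot\Psi,
\]
which is at most $Cs^{d-1}\|f\|_s$ in absolute value.
\end{proof}

Next we show that $\cL_Q$ is almost local. Consider two cells $Q,Q'$ carrying realizations $a,a'$ of the same medium. Let $y\in\partial Q$ and $y'\in\partial Q'$ lie on faces with the same label and normal. For $r\le\min\{\rho(y),\rho(y')\}$, identify $B_r(y)$ with $B_r(y')$ by translation. In the next lemma, $\preceq$ refers to the larger of the two values of $L$ and of $M$.

\begin{lemma}\label{lem:local}
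Suppose that $a=a'$ on $B_r(y)$. If $f$ is Lipschitz and supported in $B_s(y)$, with $1\le s\le r/8$, then
\[
|\cL_Q(f)-\cL_{Q'}(f)|\preceq s^dr^{-1}\sup|\nabla f| .
\]
\end{lemma}

\begin{proof}
The function $h:=(v-\xi\cdot x)-(v'-\xi\cdot x)$ is a local solution for $a^\top$ in $B_r(y)$. Off the face,
\[
\nabla h=\nabla\theta-\nabla\theta'+\nabla(\chi_\xi^*-\chi_\xi^{*\prime}).
\]
The difference of the correctors is $a^\top$-harmonic in $B_r(y)\setminus\partial Q$. By Caccioppoli's inequality and the definition of $M$, it satisfies \eqref{eq:decay} for $x\in B_{r/2}(y)$. The covering in Step~3 above gives $\av{|\nabla h|}_{B_{r/2}(y)}\preceq1/r$. The second estimate in \eqref{eq:morrey} then gives $[\nabla h]_{r/4,y}\preceq1/r$. By Lemma~\ref{lem:flat},
\[
[\nabla h]_{s,y}\preceq1/r,\qquad[\nabla h]_{1,\tilde y}\preceq1/r\quad\text{for }\tilde y\in\partial Q\cap B_s(y).
\]
The set $B_s(y)\cap\{t<1\}$ is covered by $Cs^{d-1}$ such unit balls, and $\sup|f|\le Cs\sup|\nabla f|$. Now apply \eqref{eq:fluxbound}.
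\end{proof}

\begin{lemma}\label{lem:surface}
There are bounded matrices $\cS_\Gamma$, with the dependence stated in Theorem~\ref{thm:main}, for which the following holds. Let $y\in\Gamma$ and $1\le s\le\rho(y)/16$. If $f\in C^2$ is supported in $B_s(y)$ and $|\nabla^kf|\le s^{-k}$ for $k=0,1,2$, then
\[
\Bigl|\E\cL_Q(f)-\xi\cdot\cS_\Gamma\int_\Gamma f\Bigr|\le CL^\kappa s^{d-2}.
\]
\end{lemma}

\begin{proof}
Let $\kappa\in(0,1)$.

\medskip\noindent\textbf{Step 1. The functional of an infinite face.}
Call $(Q',y')$ \emph{equivalent} to $(Q,y)$ if the marked faces have the same label and normal, $y'-y\in\Z^d$, and, for a seam, $L'-L\in\Z$. On a seam we represent the marked point on the lower of the two sides. For an $\R^d$-stationary medium we drop both arithmetic conditions.

For equivalent cells, the coefficients on the balls of radius $r=\frac12\min\{\rho(y),\rho(y')\}$ have the same law. For a seam this uses that the two halves of the ball come from regions at distance at least $32$, and are independent by \eqref{eq:medium}. We can therefore couple the two media so that they agree on these balls. Lemma~\ref{lem:local} gives
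\begin{equation}\label{eq:couple}
|\E\cL_Q(f)-\E\cL_{Q'}(f)|\le C\max\{L,L'\}^\kappa s^dr^{-1}\sup|\nabla f|\qquad(s\le r/8).
\end{equation}

Call $(Q',y')$ \emph{centred} if $\rho(y')\ge L'/4$. Every unit interval in $[64,\infty)$ contains the side length of a centred equivalent cell. Summing \eqref{eq:couple} over dyadic sizes shows that $\E\cL_{Q'}(f)$ has a limit $\cL_\infty(f)$ as $L'\to\infty$ through such cells, and that
\begin{equation}\label{eq:limit}
|\E\cL_Q(f)-\cL_\infty(f)|\le CL^\kappa s^d\rho(y)^{-1}\sup|\nabla f| .
\end{equation}
In coordinates $(x',x_d)$ centred at the marked point, with the face at $x_d=0$, the linear functional $\cL_\infty$ acts on compactly supported fields on a half space, or on $\R^d$ for a seam. It is invariant under integer translations in $x'$, because these translations of the marked point preserve equivalence. Apply \eqref{eq:limit} and Lemma~\ref{lem:size} in a centred cell of side between $64s$ and $64s+1$. For all $s\ge1$ and $f\in C^2$ supported in $B_s$, this gives
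\begin{equation}\label{eq:Linf}
|\cL_\infty(f)|\le Cs^{d-1+\kappa}\|f\|_s ,
\end{equation}
where the first supremum in $\|f\|_s$ is now over $\{x_d=0\}$.

\medskip\noindent\textbf{Step 2. Periodization.}
Let $w_s(x')$ be the convolution of $\mathbf 1_{(0,1)^{d-1}}$ with a standard mollifier of scale $s$. Its integer translates sum to one, and $|\nabla^kw_s|\le Cs^{1-d-k}$. Put $f^\#:=\sum_{z\in\Z^{d-1}}f(\cdot+z)$. Translation invariance gives $\cL_\infty(f)=\cL_\infty(w_sf^\#)$.

Let $P$ be a $C^2$ field that is periodic in $x'$ and has bounded support in $x_d$. By the last identity, $\ell(P):=\cL_\infty(wP)$ is the same for all smooth compactly supported $w(x')$ whose integer translates sum to one. Moreover, $\cL_\infty(f)=\ell(f^\#)$. If $P$ vanishes for $|x_d|\ge2s$, then $\sup|P|\le Cs\sup|\nabla P|$, and \eqref{eq:Linf} with $w=w_s$ gives
\begin{equation}\label{eq:ell}
|\ell(P)|\le Cs^\kappa\|P\|_s .
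\end{equation}

\medskip\noindent\textbf{Step 3. The surface coefficient.}
Fix $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=1$, and let $\psi_s(x)=\psi(x_d/s)$. For $e\in\R^d$ and $s\le s'\le2s$ we have $\|(\psi_{s'}-\psi_s)e\|_s\le C|e|/s$. By \eqref{eq:ell}, the limit
\[
\xi\cdot\cS_\Gamma e:=\lim_{s\to\infty}\ell(\psi_se)
\]
exists, is bounded by $C|e|$, and is attained with error at most $Cs^{\kappa-1}|e|$. It is bilinear in $(\xi,e)$. Moving $y$ along $\Gamma$ only translates $w$, and so does not change $\ell(\psi_se)$. Hence $\cS_\Gamma$ has the stated dependence.

For $f$ as in the statement, let $e=\int_\Gamma f$, so that $|e|\le Cs^{d-1}$. On the face, $f^\#$ is a Riemann sum for $e$ with error at most $Cs^{d-2}$. It follows that $\|f^\#-\psi_se\|_s\le Cs^{d-2}$. By \eqref{eq:ell}, $|\cL_\infty(f)-\xi\cdot\cS_\Gamma e|\le Cs^{d-2+\kappa}$. Combine this with \eqref{eq:limit}.
\end{proof}

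\subsection{Two-scale expansion and the mean gradient}

Define $P:=\min\{1,(t-4)_+\}\nabla\bar u$ on $Q$, and $P:=0$ outside. By Lemma~\ref{lem:ubar},
\begin{equation}\label{eq:P}
|P|\le CN,\qquad|\nabla\bar u-P|+|\nabla P|\le CN/(1+t).
\end{equation}
Let $(\omega_z')$ be an independent copy of $(\omega_z)$. A superscript $z$ indicates that $\omega_z$ has been replaced by $\omega_z'$. Thus $a-a^z$ vanishes outside $K_z:=z+(-1,2)^d$.

\begin{lemma}\label{lem:twoscale}
With $\beta$ as in Lemma~\ref{lem:ubar},
\begin{gather}
\int_Q|\nabla u-(e_k+\nabla\chi_k)P_k|^2\preceq L^{d-\beta},\label{eq:twoscale}\\
|\av{\nabla u-\nabla\bar u}_Q|\preceq L^{-\beta},\qquad
\E\bigl|\av{\nabla u}_Q-\E\av{\nabla u}_Q\bigr|^2\le CL^{2-d-2\alpha}.\label{eq:G}
\end{gather}
\end{lemma}

\begin{proof}
We have $u-\bar u-\chi_kP_k\in V$ and
\[
a\nabla(\bar u+\chi_kP_k)=\A\nabla\bar u+\nabla\cdot(\sigma_kP_k)+(a-\A)(\nabla\bar u-P)+(\chi_ka-\sigma_k)\nabla P_k .
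\]
The second term on the right is orthogonal to all gradients. The energy estimate therefore bounds the left-hand side of \eqref{eq:twoscale} by $C\int(|\nabla\bar u-P|^2+|\Phi|^2|\nabla P|^2)$. On the support of $P$, the weights in \eqref{eq:P} vary by a bounded factor over unit cubes. Hence \eqref{eq:N2} gives \eqref{eq:twoscale}.

If $\bar u$ is affine, then up to a constant $u$ solves \eqref{eq:v} with $a$ in place of $a^\top$ and with slope $\bar p=\nabla\bar u$. With $\theta$ its boundary layer, \eqref{eq:decay2} gives $|\int_Q\nabla(u-\bar u)|=|\int_Q\nabla(\theta+\zeta\chi_{\bar p})|\preceq L^{d-1}$.

In general, let $w\in V$ solve the cell problem for $a^\top$ with $(p,g)=(0,\xi)$. Then
\[
\int_Q\xi\cdot\nabla(u-\bar u)=\int_Q\nabla w\cdot a\nabla(u-\bar u)=-\int_Q\nabla\bar u\cdot(a-\A)^\top\nabla w .
\]
By \eqref{eq:flux} with $f=P$, this is bounded by $C\int(|\nabla\bar u-P|+|\Phi||\nabla P|)|\nabla w|$. The first two choices of $\beta$ in Lemma~\ref{lem:ubar} are valid for the problem defining $w$ as well. Insert the expansion \eqref{eq:twoscale} of $\nabla w$, and use \eqref{eq:P}, \eqref{eq:N2} and the Cauchy--Schwarz inequality. The result is $\preceq L^{d-\beta}$. This proves the first bound in \eqref{eq:G}.

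Finally, $\int_Q\xi\cdot\nabla(u-u^z)=\int_Q\nabla w^z\cdot(a^z-a)\nabla u$, and $\|\nabla w^z\|_{L^2(K_z\cap Q)}\le CL^{1-\alpha}$ by Lemma~\ref{lem:DG}. The squares of these differences have sum at most $CL^{2-2\alpha}L^d$. The Efron--Stein inequality gives the second bound.
\end{proof}

\section{Error expansion and sharpness for RVE reconstruction}\label{sec:proofs}

One identity controls both the bias and the fluctuation. For a coefficient $b$ with values in $\mathbb M(\lambda,\Lambda)$, let $u_b$ and $v_b$ solve \eqref{eq:cell} and \eqref{eq:v} with $b$ in place of $a$, keeping $\A$ fixed. Put $T(b):=\int_Q\xi\cdot(b-\A)\nabla u_b$, so that $T:=T(a)=L^d\xi\cdot R$.

\begin{lemma}\label{lem:identity}
For any two such coefficients, $T(b)-T(c)=\int_Q\nabla v_b\cdot(b-c)\nabla u_c$. In particular,
\begin{equation}\label{eq:identity}
T=\cL_Q(\nabla\bar u),\qquad T-T^z=\int_Q\nabla v^z\cdot(a-a^z)\nabla u .
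\end{equation}
\end{lemma}

\begin{proof}
Write
\[
T(b)-T(c)=\int_Q\xi\cdot(b\nabla u_b-c\nabla u_c)-\int_Q\A^\top\xi\cdot\nabla(u_b-u_c).
\]
The flux difference is orthogonal to $\nabla V$, so $\xi$ may be replaced by $\nabla v_b$ in the first integral. Since $u_b-u_c\in V$, we may replace $\A^\top\xi$ by $b^\top\nabla v_b$ in the second. This gives the identity. Now take $(b,c)=(a,\A)$ and $(b,c)=(a^z,a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Take a Whitney partition of unity $1=\psi_0+\sum_{j\ge1}\psi_j$ on $\widehat Q$ relative to the edges. Here $\psi_0$ is supported in $\{\rho\le200\}$. For $j\ge1$, $\psi_j$ is supported in $B_{r_j}(x_j)$ with $r_j=\rho(x_j)/100\ge1$, these balls have bounded overlap, and $|\nabla^k\psi_j|\le Cr_j^{-k}$. Put $f_j=\psi_j\nabla\bar u$. For $j\ge1$, this field is smooth, also across seams, and Lemma~\ref{lem:ubar} gives $|\nabla^kf_j|\le CN(x_j)r_j^{-k}$ for $k\le2$.

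If $B_{r_j}(x_j)$ contains a point $y\in\partial Q$, apply Lemma~\ref{lem:surface} in $B_{2r_j}(y)$. Otherwise apply Lemma~\ref{lem:size}. In both cases,
\[
\Bigl|\E\cL_Q(f_j)-\sum_\Gamma\xi\cdot\cS_\Gamma\int_\Gamma f_j\Bigr|\le CL^\kappa N(x_j)r_j^{d-2}.
\]
By \eqref{eq:N1} and a dyadic decomposition,
\[
\sum_{j\ge1}N(x_j)r_j^{d-2}\le C\int_{\{\rho\ge1\}}N\rho^{-2}\le CL^{d-1-\beta}\log L .
\]
For the remaining piece, \eqref{eq:decay2} and \eqref{eq:N1} give
\[
|\cL_Q(f_0)|\le C\int_{\{\rho\le201\}}[\nabla v]_{1,x}[N]_{1,x}\,\mathrm dx\preceq L^{d-1-\beta},\qquad
\int_{\partial Q}|f_0|\le CL^{d-1-\beta}.
\]
Sum over $j$, use \eqref{eq:identity}, and divide by $L^d$. This proves \eqref{eq:bias} for every $\gamma<\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
We take $\beta=\alpha$, so that $N=(L/\rho)^{1-\alpha}$. Sums run over the at most $CL^d$ sites $z$ for which $K_z$ meets $Q$. Replace $M$ by the maximum of $M$ and these $M^z$. This preserves the bound $\E M^q\le CL^\kappa$.

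\medskip\noindent\textbf{Step 1. The influence of one site.}
Define random matrices $D_z$ by
\[
\xi\cdot D_ze:=\int_{K_z}(\xi+\nabla\chi_\xi^{*,z})\cdot(a-a^z)(e+\nabla\chi_e).
\]
They form a stationary field with moments of all orders. If $P(z)\ne0$, then $K_z\subset Q$. Hence \eqref{eq:identity} gives
\begin{align*}
T-T^z-\xi\cdot D_zP(z)
={}&\int_Q\nabla v^z\cdot(a-a^z)\bigl(\nabla u-(e_k+\nabla\chi_k)P_k(z)\bigr)\\
&+\int_Q\nabla\theta^z\cdot(a-a^z)(e_k+\nabla\chi_k)P_k(z).
\end{align*}
Apply \eqref{eq:decay2} to $v^z$ and $\theta^z$. The sum over $z$ of the squares is then
\[
\preceq\int_Q|\nabla u-(e_k+\nabla\chi_k)P_k|^2+\sum_z\sup_{K_z}|\nabla P|^2+\int_{\{t\ge1\}}N^2t^{-2\alpha}.
\]
The first two terms are $\preceq L^{d-\alpha}$ by \eqref{eq:twoscale}, \eqref{eq:P} and \eqref{eq:N2}. The third is at most $CL^{d-2\alpha}\int_1^L\rho^{-1}\,\mathrm d\rho$. Therefore
\begin{equation}\label{eq:influence}
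\sum_z\E|T-T^z-\xi\cdot D_zP(z)|^2\le CL^{d-\alpha/2}.
\end{equation}

\medskip\noindent\textbf{Step 2. A stationary martingale.}
Order $\Z^d$ lexicographically. Let $\cF_z^-$ be generated by the $\omega_y$ with $y$ before $z$, and let $\cF_z$ include $\omega_z$ as well. Put $Z_z:=\E[D_z\,|\,\cF_z]$. Since $T$ depends on finitely many variables,
\[
T-\E T=\sum_z\E[T-T^z\,|\,\cF_z],\qquad\E[T-T^z\,|\,\cF_z^-]=0 .
\]
We also have $\E[Z_z\,|\,\cF_z^-]=0$. To see this, consider Dirichlet problems with slope $p$ on growing cubes centred at $z$. Lemma~\ref{lem:decay} applies to both $v^z$ and $u$, so for these problems
\begin{equation}\label{eq:Dlimit}
T-T^z\to\xi\cdot D_zp\qquad\text{in }L^2(\mathbb P).
\end{equation}
Thus $\E[D_z\,|\,\cF_z^-]=0$. Returning to the given problem, orthogonality of martingale differences and \eqref{eq:influence} give
\begin{equation}\label{eq:pathwise}
\E\Bigl|L^{d/2}(R-\E R)-L^{-d/2}\sum_zZ_zP(z)\Bigr|^2\le CL^{-\alpha/2}.
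\end{equation}
As $\sum_z|P(z)|^2\le CL^d$, the variance bound follows.

\medskip\noindent\textbf{Step 3. The limit.}
Let $W$ be the white noise with covariance $\E[Z_0\otimes Z_0]$ per unit volume. Let $c_L$ be deterministic, finitely supported, matrix-valued weights on $\Z^d$ such that $c_L(\lfloor Lx\rfloor)\to c(x)$ in $L^2(\R^d)$. We claim that
\begin{equation}\label{eq:clt}
L^{-d/2}\sum_zc_L(z):Z_z\longrightarrow\int c:W(\mathrm dx)\qquad\text{in law}.
\end{equation}
By orthogonality and approximation in $L^2$, it suffices to treat $c_L(z)=c(z/L)$, with $c$ constant on each of finitely many cubes and zero elsewhere. The field $\E[Z_z\otimes Z_z\,|\,\cF_z^-]$ is stationary, ergodic and integrable. By the mean ergodic theorem, the sum of the conditional variances converges to the variance of the right-hand side. The Lindeberg condition holds because $Z_0\in L^2$. The martingale central limit theorem \cite[Corollary~3.1]{HH} gives \eqref{eq:clt}.

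By \eqref{eq:P} and \eqref{eq:N2}, $P(\lfloor Lx\rfloor)\to\mathbf 1_Y\nabla U(x)$ in $L^2(\R^d)$. The field $Z$ does not depend on the cell problem. Hence \eqref{eq:pathwise}, \eqref{eq:clt} and the Cram\'er--Wold device give the joint convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\mathcal R=F-\A G$, whose columns are the $d$ residuals. By \eqref{eq:G}, $\E G=\bar G+\mathcal O(L^{-\gamma})$, and $G-\E G$ is of order $L^{1-d/2-\alpha}$ in $L^2(\mathbb P)$. Thus $\E G$ is invertible for large $L$, and $G\to\bar G$ in probability. When $G$ is invertible,
\[
\A_L-\A=\E\mathcal R\,(\E G)^{-1}+\Bigl[(\mathcal R-\E\mathcal R)G^{-1}+\E\mathcal R\,\bigl(G^{-1}-(\E G)^{-1}\bigr)\Bigr].
\]
By \eqref{eq:bias}, the first term is $S/L+\mathcal O(L^{-1-\gamma})$, with a constant that also depends on $|\bar G^{-1}|$. Define $L^{-d/2}\mathcal N_L$ to be the bracket, which vanishes for a periodic medium. Since $|\E\mathcal R|\le C/L$, its second term is of order $L^{-d/2-\alpha}$ in probability. Theorem~\ref{thm:main}(ii) gives the limit of $\mathcal N_L$.

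Under the last hypotheses, the cells of side $L$ and $2L$ have the same $S$, which cancels in $2\A_{2L}-\A_L$. The remainders are $o(L^{-d/2})$. The pair $(\mathcal N_L,\mathcal N_{2L})$ has a centred Gaussian limit, by \eqref{eq:pathwise} for both cells and \eqref{eq:clt}.
\end{proof}

To prove sharpness at arbitrary contrast, we show that the surface term is analytic in the coefficient. This relies on the algebraic remainder in \eqref{eq:bias}.

\begin{lemma}\label{lem:analytic}
Let $a_\tau=a_0+\tau a_1$, for $\tau$ in an open interval, be media built from the same variables $\omega_z$, with common ellipticity constants. Fix a cell problem, and let $\vartheta=0$ and $L=2^n$. Around each point of the interval there is a complex disc on which the functions $\tau\mapsto L\,\E R$ are holomorphic and converge uniformly as $n\to\infty$.
\end{lemma}

\begin{proof}
By a Neumann series, $\nabla u$ is holomorphic in $\tau$, with $\av{|\nabla u|^2}_Q\le C$, on a disc independent of $L$ and of the realization. For the periodic scheme, $\E F\to\A$ at real $\tau$ by \eqref{eq:bias}. Vitali's theorem shows that $\A$ extends to a bounded holomorphic function on the disc.

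Thus $h_n:=L\,\E R$ is holomorphic, and $|h_{n+1}-h_n|\le C2^n$ on the disc. On the real diameter, \eqref{eq:bias} gives $|h_{n+1}-h_n|\le C2^{-\gamma n}$. The harmonic measure of the diameter in either half disc tends to one near the centre. By the two-constants theorem \cite[Section~4.3]{Ransford}, $|h_{n+1}-h_n|\le C2^{-\gamma n/2}$ on a smaller disc.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(i) In both schemes $S=\sum_\Gamma\cS_\Gamma$. Since $a$ is symmetric, $v$ itself solves a cell problem, with homogenized solution $\xi\cdot x$. For this problem $\E T=L^{d-1}(\xi\cdot S\xi+o(1))$, and testing \eqref{eq:v} gives
\[
T=\pm\Bigl(\int_Q\nabla v\cdot a\nabla v-L^d\xi\cdot\A\xi\Bigr),
\]
with the upper sign for Dirichlet and the lower sign for Neumann conditions. Let $q=a(\xi+\nabla\chi_\xi)$. The integral $\int_Q\nabla v\cdot q$ equals $\int_Q\xi\cdot q$ in the first case and $\int_Q\A\xi\cdot(\xi+\nabla\chi_\xi)$ in the second. Both have expectation $L^d\xi\cdot\A\xi$, and so does $\int_Q(\xi+\nabla\chi_\xi)\cdot q$. Expanding the square, we find
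\[
\pm\,\xi\cdot S\xi=\lim_{L\to\infty}L^{1-d}\,\E\int_Q\nabla\theta\cdot a\nabla\theta\ge0 .
\]

Suppose that this limit is zero. In the Dirichlet case $\theta=-\chi_\xi$ on $\partial Q$. Apply the trace and Poincar\'e inequalities in $cL^{d-1}$ disjoint unit cubes along a face. By stationarity, the trace of $\chi_\xi$ is almost surely constant on each unit $(d-1)$-cube parallel to that face. As this holds in every coordinate direction and $d\ge2$, we get $\nabla\chi_\xi=0$.

In the Neumann case, $\int_Qa\nabla\theta\cdot\nabla\varphi=-\int_Q(q-\A\xi)\cdot\nabla\varphi$ for all $\varphi\in C_c^\infty(\R^d)$. Use $c_\varphi L^{d-1}$ disjointly supported translates of $\varphi$ along a face. Stationarity gives $\int_{\{x_k>s\}}(q-\A\xi)\cdot\nabla\varphi=0$ almost surely, for every $s$ and $k$. Integrating in $s$ and using $\nabla\cdot q=0$, we obtain $\int\varphi\,e_k\cdot(q-\A\xi)=0$. Hence $q=\A\xi$.

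\medskip
(ii) The example makes precise the effect of cut particles discussed in \cite{SJO}. From a Poisson process, delete every point that has another point within Euclidean distance $1/2$. The remaining points $x_i$ form an isotropic stationary process of some intensity $\nu>0$. Attach independent, identically distributed marks $m_i\in[-1,1]$ with $\E m=0$ and $\E m^3>0$. With $O$ the Euclidean ball of radius $1/4$, let
\[
b=\sum_im_i\mathbf 1_{x_i+O}.
\]
Then $(1+\tau b)I$ is a medium for $|\tau|<1$, and $\A$ is a multiple of $I$. In both schemes $\bar G=I$ and the diagonal entries of $G$ equal one, so $\tr(F-\A G)=\tr F-\tr\A$. By Lemma~\ref{lem:analytic}, $\tr S$ is analytic on $(-1,1)$. Let $s_3$ and $c_L$ be the coefficients of $\tau^3$ in $\tr S$ and $\E\tr F$ at $\tau=0$. The same lemma shows that $c_L$ has a limit $c_\infty$ along $L=2^n$, and that $s_3=\lim L(c_L-c_\infty)$. It suffices to prove $s_3>0$.

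Let $\Pi_j$ be the orthogonal projection of $L^2(Q)^d$ onto $\nabla V$ for the $j$-th problem. Since $\Pi_je_j=0$, we have $\nabla u_j=\sum_{n\ge0}(-\tau\Pi_jb)^ne_j$. It follows that $c_L=\sum_j\E\av{b\,|\Pi_j(be_j)|^2}_Q$. On averaging over the marks, only the terms containing the same particle three times survive. With $\Omega_x=(x+O)\cap Q$, Campbell's formula gives
\[
c_L=\nu\,\E m^3\,L^{-d}\int_{\R^d}\int_{\Omega_x}|H_x|^2\,\mathrm dy\,\mathrm dx,
\]
where $H_x$ has the columns $\Pi_j(\mathbf 1_{\Omega_x}e_j)$ and the norm is the Frobenius norm.

By Fourier series in the periodic scheme, and by cosine series in the mixed scheme, $H_x=\nabla^2n_x$. Here $\Delta n_x=\mathbf 1_{\Omega_x}-|\Omega_x|L^{-d}$, with periodic and homogeneous Neumann conditions respectively. Let $H_x^\circ$ be the trace-free part, and let $\mathcal D_L(x)=\int_{\Omega_x}|H_x^\circ|^2$, which lies in $[0,C]$. Since $|H_x|^2=(\tr H_x)^2/d+|H_x^\circ|^2$ and $\int|\Omega_x|\,\mathrm dx=|O|L^d$,
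\begin{equation}\label{eq:c3}
c_L=\nu\,\E m^3\Bigl(\frac{|O|}d+L^{-d}\int\mathcal D_L(x)\,\mathrm dx+\mathcal O(L^{-d})\Bigr).
\end{equation}

Extend $n_x$ periodically or by even reflection, and let $L\to\infty$ in one of two regimes. In the first, $x\in Q$ and $t(x)\to\infty$, and we let $\Omega=x+O$. In the second, $x\in Q$, $t(x)\in(0,1/4)$ is fixed and $\rho(x)\to\infty$. We then let $\Omega$ be the truncated ball $\Omega_x$ for the periodic scheme, and the connected open set formed by $\Omega_x$ and its mirror image for the mixed scheme. Let $n_\Omega$ be the Newtonian potential with $\Delta n_\Omega=\mathbf 1_\Omega$. In both regimes $\nabla^2(n_x-n_\Omega)$ is harmonic and bounded in $L^2$ on balls about $x$ whose radii tend to infinity. It therefore tends to zero uniformly on $\Omega$.

In the first regime $\nabla^2n_\Omega=I/d$ in $\Omega$, so $\mathcal D_L(x)\to0$. Hence $c_\infty=\nu\,\E m^3|O|/d$. In the second regime $\mathcal D_L(x)$ has a positive limit. Otherwise $n_\Omega(y)=|y-y_0|^2/(2d)+\text{const}$ in $\Omega$, for some $y_0$. Every angular derivative of $n_\Omega$ about $y_0$ would then be continuous, zero on $\overline\Omega$, harmonic outside $\overline\Omega$ and vanishing at infinity, and hence identically zero. Thus $\mathbf 1_\Omega$ would be radial, which it is not. Fatou's lemma now gives $\liminf L^{1-d}\int\mathcal D_L>0$, and \eqref{eq:c3} yields $s_3>0$.

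\medskip
(iii) The media $(1-\tau)a+\tau a'$ are uniformly elliptic for $\tau$ in a neighbourhood of $[0,1]$. By Lemma~\ref{lem:analytic}, $S$ is analytic there. It is nonzero at $\tau=1$, so it has finitely many zeros in $[0,1]$.

\medskip
(iv) Consider the Dirichlet problems with $p=\xi$ on cubes centred at the origin. Up to a deterministic constant, $T$ is the minimal energy, so $T-T^0\ge(\omega_0-\omega_0')\int_Y|\nabla u|^2$. By the energy estimate, changing $\omega_0$ changes $\int_Y|\nabla u|^2$ by at most a bounded factor. Exchanging $\omega_0$ and $\omega_0'$ changes the sign of $T-T^0$. Therefore
\[
\E[\omega_0(T-T^0)]=\E[(\omega_0-\omega_0')_+(T-T^0)]\ge c\operatorname{Var}(\omega_0)\,\E\int_Y|\nabla u|^2 .
\]
Let $L\to\infty$, using \eqref{eq:Dlimit} and \eqref{eq:decay2}. We obtain $\E[\omega_0\,\xi\cdot Z_0\xi]\ge c\operatorname{Var}(\omega_0)|\xi|^2>0$. Hence $\E(\xi\cdot Z_0\xi)^2$, which is the variance of $\xi\cdot W(Y)\xi$, is positive.
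\end{proof}

\end{document}
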